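\documentclass[aip,jmp,preprint]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ds}{\mathsf d}
\newcommand{\E}{\mathcal E}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rk}{Remark}

\begin{document}

\title{A finite-dimensional monomer-dimer model with attractive interaction. The critical point.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A monomer-dimer system with $N$ sites is placed at each point of $\Z^d$, and these cells are coupled by an attractive interaction. For every fixed large $N$ we prove that the model has a line of first-order transitions which ends at a critical point. Near this point the equation of state has the Landau form, with exponents $\boldsymbol\beta=1/2$, $\boldsymbol\gamma=1$, $\boldsymbol\delta=3$. The result holds for an exponentially decaying attraction in dimension $d\ge15$, and for a slowly decaying attraction in every dimension. No symmetry between the phases is assumed, and the proof covers a general class of lattice fluids.
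\end{abstract}

\maketitle

\section{Introduction and results}

A system of monomers and dimers with only the hard-core interaction has no phase transition \cite{HL}. It may condense if particles of the same kind attract each other \cite{Ch}. Alberici, Contucci and Mingione \cite{ACM} solved the attractive model on the complete graph. In the plane of the monomer field $h$ and the attraction $J$, the monomer density jumps across a curve, the \emph{wall}. The wall ends at a critical point with the exponents of the mean-field ferromagnet; the fluctuations were later described in \cite{ACFM,Chen}. No symmetry exchanges monomers and dimers, so this is a critical point of liquid-vapour type, and its ferromagnetic exponents are an instance of universality.

The natural question is whether this picture survives in finite dimension. For systems without symmetry, the known results concern the wall away from its end point. They come from Pirogov-Sinai theory \cite{PS,LMP} or from reflection positivity \cite{BC,BCC,HJLP}, and they need a jump which is large compared with the corrections to mean-field theory. Critical behaviour, on the other hand, has been established for Ising, $\varphi^4$ and related spin models \cite{A,AF,GK,BBS,DMPS}, and for lattice gases which map exactly onto them \cite{Me}. In all these cases a symmetry locates the wall in advance. To our knowledge, for a translation invariant fluid on $\Z^d$ with no such symmetry, even the existence of a critical point at the end of the wall has not been proved.

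Here we prove it, and compute the exponents. We place at each point of $\Z^d$ a cell, that is a copy of the complete graph with $N$ vertices. The attraction between cells is given by the kernel $(1+\kappa(-\Delta)^{\alpha/2})^{-1}$. Cells are used in a similar way by He, Jauslin, Lebowitz and Peled \cite{HJLP}. We treat two cases:
\begin{equation}\label{cases}
\alpha=2,\ \ d\ge15;\qquad\text{or}\qquad 0<\alpha<1,\ \ \alpha\le 2d/15 .
\end{equation}
In the first case the attraction decays exponentially, and the model is equivalent to a nearest-neighbour scalar field with a non-even potential. In the second it decays as a power, and $d=1,2,3$ are allowed. The number $N$ is large but \emph{fixed}.

We show that there is a point $(h_c,J_c)$, with density $m_c$, near which
\begin{equation}\label{landau}
h-h_0(J)=b\,(m-m_c)^3-a\,(J-J_c)(m-m_c)+o\big(|m-m_c|^3+|J-J_c|^{3/2}\big).
\end{equation}
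Here $a,b>0$ and $h_0$ is a $C^1$ function. For $J\le J_c$ the density is continuous in $h$. The maximal compressibility diverges as $(J_c-J)^{-1}$, and the critical structure factor is of order $|k|^{-\alpha}$. For $J>J_c$ the density jumps across a wall tangent to the graph of $h_0$. To leading order the two coexisting densities are symmetric about $m_c$.

We follow the free energy while the fluctuations of longer and longer wavelength are switched on. This is the flow of Parola and Reatto \cite{PR} and of Wetterich \cite{We}, the Legendre transform of Polchinski's equation \cite{Po}. We control it without truncation, by two estimates which hold for arbitrary inhomogeneous density profiles. The first bounds all the derivatives of the free energy in terms of the covariance. Its starting point is related to the work of Brydges and Kennedy \cite{BK} and to the stochastic form of Polchinski's equation \cite{BBD}. The second recovers the covariance from four derivatives of the free energy; the terms which break the symmetry are handled here. We then apply the infrared bound to the renormalised free energy, as Biskup and Chayes \cite{BC} did for the mean-field one.

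The result has three limitations. Condition (\ref{cases}) is stronger than the expected one, $d>2\alpha$. Dimers do not join different cells. For $J>J_c$ we do not exclude further jumps off the wall, although by (\ref{landau}) they would be of smaller order.

Section \ref{sec:model} defines the model and states the main theorem. Section \ref{sec:var} derives a one-dimensional variational principle, which is analysed in Section \ref{sec:analysis}. The Appendix collects the properties of a single cell and some estimates on lattice operators.

\section{Imitative monomer-dimer model on a lattice of cells}\label{sec:model}

Fix $\kappa>0$ and $d,\alpha$ as in (\ref{cases}), so that $d/\alpha\ge7.5$. Let $\Lambda=(\Z/L\Z)^d$ with $L$ even, let $\Delta$ be its Laplacian, and set
\[ A:=\kappa(-\Delta)^{\alpha/2},\qquad K:=(1+A)^{-1}. \]
The matrix $K$ is symmetric, with positive entries and unit row sums.

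\begin{df}
A configuration is a family $D=(D_x)_{x\in\Lambda}$ of matchings of the complete graph with $N$ vertices. The monomer density of the cell $x$ is $m_x:=1-2|D_x|/N$. For $h\in\R$ and $J>0$ the partition function is
\[ Z_\Lambda:=\sum_D N^{-\sum_x|D_x|}\exp N\Big(h\sum_x m_x+\frac J2\sum_{x,y}K_{xy}\big[m_xm_y+(1-m_x)(1-m_y)\big]\Big). \]
The pressure $\lim_{L\to\infty}(N|\Lambda|)^{-1}\log Z_\Lambda$ exists, since the interaction is summable, and it is convex in $h$. Its right and left derivatives in $h$ are the \emph{monomer densities} $m^\pm(h,J)$.
\end{df}

For a single cell this is the model of \cite{ACM}, up to a constant factor. The sum over $D_x$ defines a finite measure $\mu_N(\dd m_x)$ on $[0,1]$. Set
\[ p_N(\xi):=\frac1N\log\int e^{N\xi m}\mu_N(\dd m). \]
We only use the following properties, which are checked in Appendix A.
\begin{itemize}
\item[(P1)] $\sup_{N,\xi}|p_N^{(k)}(\xi)|<\infty$ for every $k\ge1$.
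\item[(P2)] $p_N''(\xi)\le Ce^{-c|\xi|}$ for all $N$ and $\xi$.
\item[(P3)] $p_N\to p$ pointwise, $p''$ attains its maximum $\lambda_*$ at a single point $\xi_*$, and $p^{(4)}(\xi_*)<0$.
\end{itemize}
They imply that all the derivatives of $p_N$ converge locally uniformly, and that $p_N''$ converges uniformly. The mean-field critical point is
\[ J_*:=\frac1{2\lambda_*},\qquad m_*:=p'(\xi_*),\qquad h_*:=\xi_*-(2m_*-1)J_* . \]

\begin{thm}\label{main}
Assume (\ref{cases}), and let $\mu_N$ be the monomer-dimer weights, or any finite measures on $[0,1]$ satisfying (P1)--(P3). For every sufficiently large $N$ there are numbers $h_c,J_c,m_c$, numbers $a,b,\epsilon>0$ and a $C^1$ function $h_0$ with $h_0(J_c)=h_c$, such that the following holds.
\begin{itemize}
\item[i)] If $J_c-\epsilon<J\le J_c$, then $m^+=m^-=:m$ for all $h$. Except at $(h_c,J_c)$, the compressibility $\chi:=\partial m/\partial h$ exists and is finite. Moreover
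\[ \max_h\chi(h,J)\sim\frac1{a\,(J_c-J)}\quad\text{as }J\uparrow J_c . \]
\item[ii)] If $J_c<J<J_c+\epsilon$, the density jumps at a point $h=\gamma(J)=h_0(J)+O((J-J_c)^2)$. At this point, as $J\downarrow J_c$,
\[ m^\pm-m_c\sim\pm\sqrt{a(J-J_c)/b},\qquad m^++m^--2m_c=O(J-J_c). \]
\item[iii)] As $(h,J)\to(h_c,J_c)$, both $m=m^+$ and $m=m^-$ tend to $m_c$ and satisfy (\ref{landau}).
\item[iv)] If $J_c-\epsilon<J\le J_c$ and $|h-h_c|<\epsilon$, there is a translation invariant Gibbs state of density $m$ in which $(m_x)$ has a spectral density $\hat S$ with
\[ N\hat S(k)\asymp\frac1{\chi^{-1}+|k|^\alpha}\qquad(0<|k|<\epsilon). \]
Here $\chi^{-1}=0$ at the critical point.
\end{itemize}
As $N\to\infty$ one has $(h_c,J_c,m_c)\to(h_*,J_*,m_*)$, $h_0'(J_c)\to1-2m_*$, $a\to2$ and $b\to-p^{(4)}(\xi_*)/(6\lambda_*^4)$.
\end{thm}

\begin{rk}
Parts i) and ii) give $\boldsymbol\gamma=1$ and $\boldsymbol\beta=1/2$. Along any $C^1$ curve through the critical point which is transversal to the wall, iii) gives $m^\pm-m_c\sim((h-h_0(J))/b)^{1/3}$, that is $\boldsymbol\delta=3$. For monomers and dimers $b\to8J_*^2/(3(2-m_*))$, in agreement with the amplitudes found in \cite{ACM} along the wall and along $J=J_*$.
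\end{rk}

\section{The renormalised variational principle}\label{sec:var}

We use the parameters
\[ \lambda:=\frac1{2J}\in I:=[\lambda_*/2,2\lambda_*],\qquad f:=\lambda(h-J),\qquad \xi^\pm:=\frac{m^\pm+f}\lambda=(2m^\pm-1)J+h . \]
In mean-field theory $\xi^\pm$ minimises $\frac\lambda2\xi^2-p(\xi)-f\xi$. At fixed $N$ this remains true for a renormalised potential, with an error which vanishes rapidly at the critical point. Primes denote derivatives in $\xi$.

\begin{thm}\label{var}
For large $N$ there are $\lambda_c$ in the interior of $I$ and a function $U(\xi,\lambda)$, defined for $\xi\in\R$ and $\lambda$ near $\lambda_c$, with the following properties.
\begin{itemize}
\item[i)] The derivatives $U^{(k)}$, $1\le k\le5$, and $\partial_\lambda U^{(k)}$, $1\le k\le3$, are jointly continuous. They differ by at most $C/N$ from those of $\frac\lambda2\xi^2-p_N(\xi)$.
\item[ii)] $\min_\xi U''(\xi,\lambda_c)=0$.
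\item[iii)] For every $f\in\R$,
\[ U(\xi^\pm,\lambda)-f\xi^\pm\le\min_\xi\big(U(\xi,\lambda)-f\xi\big)+C(\lambda_c-\lambda)_+^6 . \]
\end{itemize}
\end{thm}

The proof takes the rest of this section. The constants $C,c>0$ may depend on $d,\alpha,\kappa$, on the sequence $(p_N)$ and on the order of a derivative. They do not depend on $N$, $L$, $\lambda$, on the scale $t$ introduced below, or on the fields. We always take $N$ large.

\subsection{The scalar field and its flow}

Let $|\cdot|$ be the graph distance on $\Lambda$. Diameters are measured in the metric $\ds(x-y):=|x-y|^{\alpha/2}$. For an array $T$ and a weight $\omega$ set
\[ \|T\|_\omega:=\max_i\max_{x_i}\sum_{(x_j)_{j\ne i}}|T_{x_1\dots x_k}|\;\omega(\diam\{x_1,\dots,x_k\}). \]
We write $\|T\|$ for $\omega=1$, $\|T\|_{(n)}$ for $\omega(r)=(1+r)^n$, and $\|T\|_t$ for
\[ \omega_t(r):=(1+\eta\min(t,1)\,r)^4 . \]
The constant $\eta\in(0,1]$ is fixed in Proposition \ref{cov}. On vectors all these norms are the supremum norm. They are submultiplicative when one index of an array is contracted with one index of another. Contracting two indices of $T$ with a matrix $M$ gives an array of norm at most $\max_{x,y}|M_{xy}|\,\|T\|_\omega$. Finally,
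\begin{equation}\label{mom}
\|T\|_t\le\|T\|_{(4)},\qquad \|T\|_{(n)}\le(\eta\min(t,1))^{-n}\|T\|_t\quad(n\le4).
\end{equation}
A matrix is called \emph{invariant} if it commutes with the translations, reflections and coordinate permutations of $\Lambda$. Real numbers are identified with constant vectors.

The following infrared cutoff is constructed in Appendix B. A dot denotes the derivative in $t$, and a hat the Fourier transform.

\begin{lem}\label{cutoff}
There are invariant matrices $R_t$, $t\ge0$, whose $t$-derivatives are bounded in $\|\cdot\|$, uniformly in $L$, on compact subsets of $(0,\infty)$, with the following properties. Set $Q_t:=1+A+R_t$. The constants do not depend on $\eta$.
\begin{itemize}
\item[a)] $R_t$ has non-negative entries and row sums $t$, and $\dot R_t$ is positive semidefinite.
\item[b)] $Q_t=1+t+A_t-AY_t\ge1+t$. Here $A_t$ is invariant, with zero row sums and non-positive off-diagonal entries, $\|A-A_t\|\le2t$, $\|Y_t\|\le10^{-3}$ and $\|AY_t\|\le1/2$.
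\item[c)] $\|Q_t\|_t-\|Q_t\|\le C\eta t$ and $\|\dot R_t\|_t\le1.011+C\eta$. For $t\ge1$, $\|Q_t-t\|_{(4)}+\|\dot R_t\|_{(4)}\le C$.
\item[d)] For $t\ge L^{-\alpha}$, $\ \max_{x,y}|\dot R_t(x,y)|\le Ct^{d/\alpha}$ and $|\Lambda|^{-1}\sum_{k\ne0}\hat R_t(k)/\hat A(k)\le Ct^{d/\alpha}$.
\end{itemize}
\end{lem}

\begin{df}
For $\phi,f\in\R^\Lambda$ and $t\ge0$ set
\[ S_t(\phi):=\frac\lambda2(\phi,Q_t\phi)-\sum_xp_N(\phi_x),\qquad W_t(f):=\frac1N\log\int e^{N[(f,\phi)-S_t(\phi)]}\dd\phi . \]
The corresponding expectation is denoted by $\langle\cdot\rangle$.
\end{df}

Let $C_t:=(\lambda Q_t)^{-1}$. By Lemma \ref{cutoff} b), $\|C_t\|\le2/\lambda$. Insert the definition of $p_N$ in the integral. Given the variables $m=(m_x)$, the field $\phi$ is then Gaussian with mean $C_t(m+f)$ and covariance $C_t/N$. Integrating it out, we find, up to a term independent of $f$,
\begin{equation}\label{HS}
\begin{gathered}
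W_t(f)=\tfrac12(f,C_tf)+V_t(C_tf),\\
V_t(\psi):=\frac1N\log\int e^{N[\frac12(m,C_tm)+(m,\psi)]}\prod_x\mu_N(\dd m_x).
\end{gathered}
\end{equation}
Since $C_0=2JK$, we have $\frac1N\log Z_\Lambda=V_0(h-J)+\frac J2|\Lambda|$. Hence $\xi^\pm$ are the one-sided derivatives of the convex function
\[ w(f):=\lim_{L\to\infty}\big(W_0(f)-W_0(0)\big)/|\Lambda|,\qquad f\in\R. \]

By (\ref{HS}), $\nabla^2W_t\ge C_t$. For fixed $N$ and $L$, the derivatives of $W_t$ of order at least two are bounded in $f$, locally uniformly in $(t,\lambda)$, because $m_x\in[0,1]$. So we can use the \emph{profile} $\xi:=\nabla W_t(f)=\langle\phi\rangle$ as a global coordinate in place of $f$.

\begin{df}
For $\xi\in\R^\Lambda$ set $\Phi_t(\xi):=\max_f[(f,\xi)-W_t(f)]-S_t(\xi)$. For constant $\xi$ set $\bar\Phi_t(\xi):=\Phi_t(\xi)/|\Lambda|$. The \emph{effective potential} is
\[ U_t(\xi):=\frac\lambda2\xi^2-p_N(\xi)+\bar\Phi_t(\xi). \]
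\end{df}

Let $G:=\nabla^2W_t$, regarded as a function of $\xi$. Its inverse is
\begin{equation}\label{H}
H=\lambda Q_t-\diag p_N''(\xi_x)+\nabla^2\Phi_t(\xi).
\end{equation}
On $G$, $H$ and $\Phi_t$ the symbol $\nabla$ always denotes the derivative in $\xi$. Differentiating the definitions gives the flow equations
\begin{gather}
-\partial_tW_t=\frac\lambda{2N}\Tr(\dot R_t\nabla^2W_t)+\frac\lambda2(\nabla W_t,\dot R_t\nabla W_t),\label{pol}\\
\partial_t\Phi_t=\frac\lambda{2N}\Tr(\dot R_tG)\ge0,\qquad \partial_\lambda\Phi_t=\frac1{2N}\Tr(Q_tG).\label{wet}
\end{gather}
In particular, for fixed $N,L$ and $k\ge1$, $\nabla^k\Phi_t$ is continuous in $(t,\lambda)$ uniformly in $\xi$.

\begin{rk}
Integration by parts gives $f=\lambda Q_t\xi-\langle p_N'(\phi)\rangle$. Therefore $\partial\Phi_t/\partial\xi_z=p_N'(\xi_z)-\langle p_N'(\phi_z)\rangle$. The variable $\phi_z-\xi_z$ is the sum of $(C_t(m-\langle m\rangle))_z$, which is bounded by $2/\lambda$, and of a centred Gaussian of variance at most $2/\lambda$. Thus (P2) implies
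\begin{equation}\label{large}
|\partial\Phi_t/\partial\xi_z|\le Ce^{-c|\xi_z|}.
\end{equation}
\end{rk}

\subsection{From the covariance to the higher derivatives}

\begin{lem}\label{tree}
Let $u_s$, $t\le s\le T$, be smooth functions on $\R^\Lambda$ whose derivatives of order at least two are bounded. Suppose that
\[ -\partial_su=\frac1{2N}\Tr(B_s\nabla^2u)+\frac12(\nabla u,B_s\nabla u), \]
with $B_s$ continuous and positive semidefinite. Fix one of the weights above and set $n_k(s):=\sup\|\nabla^ku_s\|_\omega$. Then for $k\ge2$
\[ n_k(t)\le n_k(T)+\frac12\int_t^T\|B_s\|_\omega\sum_{j=1}^{k-1}\binom kj n_{j+1}(s)\,n_{k-j+1}(s)\,\dd s . \]
\end{lem}

\begin{proof}
The operator $\mathcal L_s:=\frac1{2N}\Tr(B_s\nabla^2)+(B_s\nabla u_s,\nabla)$ generates a diffusion $X_s$ with Lipschitz drift. Differentiating the equation $k$ times gives $-(\partial_s+\mathcal L_s)\nabla^ku=F_s$, where
\[ F_s:=\frac12\sum_{P}(\nabla\partial_Pu,B_s\nabla\partial_{P^c}u) \]
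and $P$ runs over the non-empty proper subsets of the $k$ indices. By It\^o's formula, $\nabla^ku_t(X_t)$ is the conditional expectation of $\nabla^ku_T(X_T)+\int_t^TF_s(X_s)\dd s$. Now take norms.
\end{proof}

We pass from $f$-derivatives to $\xi$-derivatives by means of $\nabla_\xi=H\nabla_f$ and $\nabla_fH=-H(\nabla^3W)H$. By induction on $k\ge1$, the array $\nabla^kG$ is a finite signed sum over trees of the following kind. The vertices carry arrays $\nabla^jW$ with $j\ge3$ and $\sum(j-2)=k$. Each internal line carries a factor $H$, and so do $k$ of the $k+2$ external lines. We call this the \emph{tree formula}.

\begin{prop}\label{higher}
Set $\epsilon_0:=\lambda_*/200$. There is a constant $t_0\ge1$, with $\epsilon_0t_0>1+\sup_{N,\xi}p_N''(\xi)$, such that the following holds.
\begin{itemize}
\item[i)] For $t\ge t_0$ and $k\ge1$, $\ \|G\|_{(4)}\le C/t$ and $\|\nabla^kG\|_{(4)}\le Ct^{-2}$.
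\item[ii)] Let $L^{-\alpha}\le t_1\le t_0$. Suppose that, for all $t\in[t_1,t_0]$ and all $\xi$,
\begin{equation}\label{hyp}
\|\dot R_t\|_t\le1.02,\qquad\|G\|_t\le\frac{1.02}{\lambda t},\qquad\|\nabla^2\Phi_t\|_{(4)}\le1 .
\end{equation}
Then $\|\nabla^kG\|_t\le Ct^{-k-1}$ for all such $t,\xi$ and every $k\ge0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{i)} We use the norm $\|\cdot\|_{(4)}$. By Lemma \ref{cutoff} c), $C_t=O(1/t)$ and $C_t^{-1}=O(t)$ for large $t$. The function $V_t$ satisfies the equation of Lemma \ref{tree} with $B_t=\lambda C_t\dot R_tC_t=O(t^{-2})$. For fixed $N,L$, its derivatives converge uniformly to those of $\sum_xp_N(\psi_x)$ as $t\to\infty$. Hence $n_2(t)\le C+C\int_t^\infty s^{-2}n_2(s)^2\dd s$. This keeps $n_2$ bounded on $[t_0,\infty)$ if $t_0$ is large. For $k\ge3$ the inequality of Lemma \ref{tree} is linear in $n_k$, so by induction every $n_k$ is bounded there.

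By (\ref{HS}), after enlarging $t_0$, we get $G=O(1/t)$, $H=O(t)$ and $\nabla^jW=O(t^{-j})$ for $j\ge3$. A tree with $i$ internal lines is therefore $O(t^{-(k+2+2i)}t^{k+i})=O(t^{-2})$. This proves i).

We also have $|\partial\Phi_t/\partial\xi_z|\le C\langle|\phi_z-\xi_z|\rangle\to0$ as $t\to\infty$. Thus $\nabla\Phi_t=-\int_t^\infty\nabla\partial_s\Phi_s\,\dd s$, and (\ref{wet}) gives
\begin{equation}\label{init}
\|\nabla^k\Phi_{t_0}\|_{(4)}\le C/N\qquad(k\ge1).
\end{equation}

\emph{ii)} We first prove a rough bound. Apply Lemma \ref{tree} to (\ref{pol}) on $[t,t_0]$, with the weight $\omega_t$. Since $\omega_t\le\omega_s$ for $s\ge t$, we have $\|B_s\|_t\,n_2(s)\le1.05/s$. For $k\ge3$, Gronwall's lemma gives
\[ n_k(t)\le Ct^{-1.05k}+C\int_t^{t_0}(s/t)^{1.05k}\sum_{j=2}^{k-2}n_{j+1}(s)\,n_{k-j+1}(s)\,\dd s . \]
As $1.05k\le3.15(k-2)$, induction on $k$ yields $\|\nabla^kW_t\|_t\le Ct^{-3.15(k-2)}$. By (\ref{H}), $\|H\|_t\le C$. The tree formula then gives the case $q=0$ of the following statement:
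\begin{equation}\label{q}
\|\nabla^kG\|_t\le C_{k,q}\,t^{-e_k}\quad\text{for all }k\ge1,\qquad e_k:=\max(k+1,\ 3.15k-q).
\end{equation}

We now show that (\ref{q}) improves itself. Assume it for some $q\ge0$. By (\ref{wet}), (\ref{init}) and Lemma \ref{cutoff} d), for $k\ge1$
\[ \|\nabla^kH\|_t\le C+C\int_t^{t_0}s^{7.5-e_{k+2}}\dd s\le Ct^{-(e_{k+2}-8.4)_+}\le Ct^{1-F(k)}, \]
where $F(k):=\max(k,\ 3.15k-q-1.1)$. The function $F$ is superadditive. The array $\nabla^kG$ is a finite sum of terms
\[ \pm\, G(\nabla^{k_1}H)G\cdots(\nabla^{k_j}H)G,\qquad k_i\ge1,\quad \textstyle\sum_i k_i=k . \]
Hence $\|\nabla^kG\|_t\le Ct^{-1-F(k)}$, which is (\ref{q}) with $q+0.1$ in place of $q$. For each $k$, finitely many iterations give $e_k=k+1$.
\end{proof}

\begin{cor}\label{bounds}
Under the hypotheses of Proposition \ref{higher} ii), for $t\in[t_1,t_0]$ and $k\ge1$,
\begin{gather}
\|\nabla^k\Phi_t\|_{(n)}\le\frac CN\ \ \text{if }n\le4,\ k+n\le7;\qquad|\partial_\lambda\bar\Phi_t^{(k)}|\le\frac CN\ \ \text{if }k\le3;\label{b1}\\
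|\partial_tU_t^{(k)}|\le\frac CN\,t^{6.5-k},\qquad|\partial_t\partial_\lambda U_t^{(k)}|\le\frac CN\,t^{2.5-k}.\label{b2}
\end{gather}
Every derivative of $\bar\Phi_t'$ in $(\xi,\lambda,t)$ is bounded, uniformly in $L$, for $t$ bounded away from $0$.
\end{cor}

\begin{proof}
By (\ref{wet}), (\ref{mom}) and Lemma \ref{cutoff} d), $\|\nabla^k\partial_t\Phi_t\|_{(n)}\le CN^{-1}t^{6.5-k-n}$. This is integrable at $0$ if $k+n\le7$. Together with (\ref{init}) it gives the first bound in each line. Next,
\begin{equation}\label{dG}
\partial_\lambda G=-G(Q_t+\nabla^2\partial_\lambda\Phi_t)G,\qquad\partial_tG=-G(\lambda\dot R_t+\nabla^2\partial_t\Phi_t)G .
\end{equation}
By (\ref{wet}), $\|\nabla^j\partial_\lambda\Phi_t\|$ is $O(t^{-j-1})$ for $t\le t_0$ and $O(1/t)$ for $t\ge t_0$, if $j\ge1$. Hence $\|\nabla^k\partial_\lambda G\|$ is $O(t^{-k-5})$ for $t\le t_0$ and $O(t^{-2})$ for $t\ge t_0$. Differentiate the first equation of (\ref{wet}) in $\lambda$, and integrate from $t$ to $\infty$. This gives the second bound in each line. The last statement follows by differentiating (\ref{wet}) and (\ref{dG}) repeatedly.
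\end{proof}

\subsection{From the higher derivatives to the covariance}

The next proposition says that the covariance in an arbitrary profile is controlled by the curvature of the effective potential, which involves constant profiles only. The point is that $\zeta$ does not depend on $t$, although the gap of $H$ can be of order $t$.

\begin{prop}\label{cov}
There are constants $\eta,\zeta\in(0,1]$ with the following property. Let $0<t\le t_0$. Suppose that $\min U_t''\ge-\epsilon_0t$ and that, for all $\xi\in\R^\Lambda$,
\begin{equation}\label{zeta}
\|\nabla^2\Phi_t\|_{(4)},\ \|\nabla^3\Phi_t\|_{(4)},\ \|\nabla^4\Phi_t\|_{(3)}\le\zeta .
\end{equation}
Then (\ref{hyp}) holds at $t$, for all $\xi$.
\end{prop}

\begin{proof}
We omit the index $t$ from $\Phi$ and $U$.

\emph{I. A comparison operator.} By (P3) and (\ref{zeta}), for small $\zeta$ the function $U''$ has a unique minimum point $\xi_0$, close to $\xi_*$, and
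\[ U''(\xi_0+y)\ge U''(\xi_0)+c\min(y^2,1)\qquad(y\in\R). \]
Fix a profile $\xi$, and let $v_x$ be $\xi_x-\xi_0$ truncated to $[-1,1]$. Then
\[ M_x:=\lambda t+U''(\xi_x)\quad\text{satisfies}\quad 0.99\,\lambda t+cv_x^2\le M_x\le C . \]
By (\ref{H}) and Lemma \ref{cutoff} b),
\begin{equation}\label{split}
H=\lambda A_t+\diag M-\lambda AY_t+\Sigma,\qquad\Sigma:=\nabla^2\Phi(\xi)-\diag\bar\Phi''(\xi_x).
\end{equation}
By the maximum principle, $G_0:=(\lambda A_t+\diag M)^{-1}$ has non-negative entries. Moreover $G_0M=1$ and $\lambda G_0A_tu=u-G_0(Mu)$. Hence, for every vector $u$,
\begin{equation}\label{G0}
\|G_0u\|\le\frac{\|u\|}{0.99\,\lambda t},\qquad\|\lambda G_0Au\|\le5\|u\| .
\end{equation}
For a vector $F$ set $[F]:=\|F\|+\|G_0|F|\,\|$. Then
\[ [1]\le C/t,\qquad[M]\le C,\qquad[v^2]\le C,\qquad[FF']\le[F^2]^{1/2}[F'^2]^{1/2}. \]
Write $u^z:=u_{\,\cdot+z}$ and
\[ \E(u)_x:=\sum_{y\ne x}|A_{xy}|(u_y-u_x)^2=(2uAu-A(u^2))_x,\qquad\tn u:=\|u\|+[\E(u)]^{1/2}. \]
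By (\ref{G0}), Lemma \ref{B2} applies to $G_0$. It gives, for every matrix $E$,
\begin{equation}\label{kato}
\begin{gathered}
[EF]\le C\|E\|_{(3)}[F],\qquad[F^z]\le C(1+\ds(z))^2[F],\\
[(u^z-u^{z'})^2]\le C(1+\ds(z)+\ds(z'))^4\tn u^2 .
\end{gathered}
\end{equation}

\emph{II. Expansion of $\Sigma$.} Let $T:=\nabla^3\Phi(\xi_0)$. We claim that
\begin{equation}\label{taylor}
\sum_y\Big|\nabla^2\Phi(\xi)_{xy}-\nabla^2\Phi(\xi_0)_{xy}-\sum_zT_{xyz}v_z\Big|\le(Ev^2)_x,\qquad\|E\|_{(3)}\le C\sqrt\zeta,
\end{equation}
for a matrix $E$ with non-negative entries. From $\xi_0$ to $\xi_0+v$ use Taylor's formula. Since $2|v_zv_{z'}|\le v_z^2+v_{z'}^2$, the remainder contributes to $E_{xz}$ at most
\[ \int_0^1\sum_{y,z'}|\nabla^4\Phi(\xi_0+sv)_{xyzz'}|\,\dd s . \]
This matrix has norm at most $\zeta$.

From $\xi_0+v$ to $\xi$ follow the path $\xi^s$, $s\ge1$, where $\xi^s-\xi_0$ is $\xi-\xi_0$ truncated to $[-s,s]$. The coordinates which move at time $s$ have unit speed, $v_z^2=1$ and $|\xi^s_z-\xi_0|=s$. So this part contributes $\int_1^\infty E^s\dd s$ to $E$, where
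\[ E^s_{xz}:=\mathbf 1(|\xi_z-\xi_0|>s)\sum_y|\nabla^3\Phi(\xi^s)_{xyz}| . \]
Approximate the second derivatives of $\partial\Phi/\partial\xi_z$ by differences of step $\delta\le1$. By (\ref{large}) and (\ref{zeta}), each term of the last sum is at most $C(\delta^{-2}e^{-cs}+\delta)$. With $\delta=e^{-cs/3}$ this is $Ce^{-cs/3}$. Use this bound when $\diam\{x,y,z\}\le\ell$, and (\ref{zeta}) otherwise. For every $\ell\ge1$ we get
\[ \|E^s\|_{(3)}\le C\ell^{3+4d/\alpha}e^{-cs/3}+1/\ell . \]
Optimising in $\ell$ gives $\|E^s\|_{(3)}\le\min(\zeta,Ce^{-c's})$. The integral over $s$ is at most $C\sqrt\zeta$, which proves (\ref{taylor}).

Define the matrices
\[ Z_0:=\nabla^2\Phi(\xi_0)-\bar\Phi''(\xi_0),\qquad(Z_1)_{xz}:=\sum_yT_{xyz}-\bar\Phi'''(\xi_0)\delta_{xz}. \]
They are invariant, have zero row sums, and $\|Z_i\|_{(4)}\le2\zeta$. Note that
\[ \bar\Phi''(\xi_x)=\bar\Phi''(\xi_0)+\bar\Phi'''(\xi_0)v_x+O(\zeta v_x^2). \]
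In $\sum_{y,z}T_{xyz}u_yv_z$ write $u_y=u_z+(u_y-u_z)$. We obtain
\begin{equation}\label{dec}
\Sigma u=Z_0u+Z_1(vu)+\mathcal R,
\end{equation}
where
\[ |\mathcal R_x|\le\big((Ev^2)_x+C\zeta v_x^2\big)\|u\|+\sum_{y,z}|T_{xyz}|\,|v_z|\,|u_y-u_z| . \]
The array $T$ is translation invariant. Hence (\ref{kato}) and the Cauchy-Schwarz inequality for $[\,\cdot\,]$ give $[\mathcal R]\le C\sqrt\zeta\,\tn u$.

\emph{III. Two bounds on $\Sigma$.} We claim that
\begin{equation}\label{two}
\|G_0\Sigma u\|\le C\sqrt\zeta\,\tn u,\qquad\|G_0(u\,\Sigma u)\|\le C\sqrt\zeta\,\tn u^2 .
\end{equation}
By Lemma \ref{B1} and (\ref{G0}), $\|G_0Z_iF\|\le C\zeta\|F\|$ for every vector $F$. With (\ref{dec}) this gives the first bound. For the second, use the identities
\begin{align*}
2u\,Z_0u&=Z_0(u^2)-\sum_z(Z_0)_{0z}\,(u^z-u)^2,\\
u\,Z_1(vu)&=Z_1(vu^2)-\sum_z(Z_1)_{0z}\,(u^z-u)(vu)^z,
\end{align*}
and estimate the two sums by (\ref{kato}).

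\emph{IV. The bound without weights.} Let $Hu=g$. Then
\[ \lambda Au=g-Mu+\lambda(t-R_t)u-\Sigma u . \]
Insert this in $\E(u)=2uAu-A(u^2)$. By (\ref{G0}), (\ref{two}) and $\|t-R_t\|\le2t$,
\[ [\E(u)]\le C\|u\|\big(\|u\|+\|g\|/t\big)+C\sqrt\zeta\,\tn u^2 . \]
For small $\zeta$ it follows that $\tn u\le C(\|u\|+\|g\|/t)$. On the other hand, (\ref{split}) gives $u=G_0g+\lambda G_0AY_tu-G_0\Sigma u$. Therefore
\[ \|u\|\le\frac{\|g\|}{0.99\,\lambda t}+0.005\,\|u\|+C\sqrt\zeta\,\big(\|u\|+\|g\|/t\big). \]
We fix $\zeta$ so small that this implies $\|G\|\le1.016/(\lambda t)$.

\emph{V. The weights.} Fix $o\in\Lambda$. Set $\Omega_x:=\omega_t(\ds(x-o))$ and $\tilde H_{xy}:=H_{xy}\Omega_y/\Omega_x$. We have $|\Omega_y/\Omega_x-1|\le\omega_t(\ds(x-y))-1$. So, by Lemma \ref{cutoff} c) and (\ref{zeta}), the absolute row sums of $\tilde H-H$ are at most $C\eta t$. By the Neumann series, those of $\tilde H^{-1}$ are at most $1.02/(\lambda t)$ if $\eta$ is small. The row $o$ of $\tilde H^{-1}$ is $(G_{oy}\Omega_y)_y$, and $G$ is symmetric. Hence $\|G\|_t\le1.02/(\lambda t)$. For small $\eta$, Lemma \ref{cutoff} c) also gives $\|\dot R_t\|_t\le1.02$.
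\end{proof}

\subsection{Proof of the variational principle}

\begin{proof}[Proof of Theorem \ref{var}]
\emph{I. Closing the estimates.} Set $t_L:=L^{-\alpha}$ and $r_t(\lambda):=\min U_t''$. Call $(t,\lambda)\in[t_L,t_0]\times I$ \emph{admissible} if $r_s(\lambda)\ge-\epsilon_0s$ for all $s\in[t,t_0]$. By (\ref{init}) and the choice of $t_0$, the inequality is strict at $s=t_0$.

The bounds of Corollary \ref{bounds} hold at every admissible pair $(t,\lambda)$. Indeed, by (\ref{init}), condition (\ref{zeta}) holds at $t_0$. Suppose that it holds on $[t_1,t_0]$, with $t_1\ge t$. Then Proposition \ref{cov} and Corollary \ref{bounds} show that it holds there with $C/N\le\zeta/2$ in place of $\zeta$. By continuity it holds on all of $[t,t_0]$. In particular, at admissible pairs,
\begin{equation}\label{adm}
|\partial_tU_t''|\le\epsilon_0/4,\qquad\tfrac12\le\partial_\lambda U_t''\le2,\qquad|r_t(\lambda)-(\lambda-\lambda_*)|\le\epsilon_N,
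\end{equation}
where $\epsilon_N\to0$ as $N\to\infty$.

\emph{II. The critical value.} If $\lambda>\lambda_*+\epsilon_N$, then $r_t(\lambda)>0$ as long as $(t,\lambda)$ is admissible. So $(t_L,\lambda)$ is admissible. Let $\lambda_L\in I$ be the smallest number such that $(t_L,\lambda)$ is admissible for all $\lambda\in[\lambda_L,2\lambda_*]$. By (\ref{adm}), $|\lambda_L-\lambda_*|\le\epsilon_N+\epsilon_0t_L$. Also by (\ref{adm}), $r_s(\lambda_L)+\epsilon_0s$ is increasing in $s$. The minimality of $\lambda_L$ then forces, for large $L$,
\begin{equation}\label{crit}
r_{t_L}(\lambda_L)=-\epsilon_0t_L .
\end{equation}

All the pairs with $t\ge4t_L$ and $\lambda\ge\lambda_L-\epsilon_0t/8$ are admissible. To see this, fix $t$ and decrease $\lambda$ from $\lambda_L$. As long as the pairs met are admissible, (\ref{adm}) and (\ref{crit}) give, for $s\ge t$,
\[ r_s(\lambda)\ge-\epsilon_0t_L-\epsilon_0s/4-2(\lambda_L-\lambda)\ge-\tfrac34\epsilon_0s . \]
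So admissibility cannot be lost.

\emph{III. The thermodynamic limit.} We use the last statement of Corollary \ref{bounds} and the Arzel\`a-Ascoli theorem. Along a subsequence, $\lambda_L$ tends to some $\lambda_c$, and $U_t(\xi)-U_t(0)$ converges locally uniformly, with all its derivatives, on
\[ \{\xi\in\R,\ 0<t<t_0,\ \lambda\in I,\ \lambda>\lambda_c-\epsilon_0t/8\}. \]
Call the limit $U_t^\infty(\xi,\lambda)$. The bounds (\ref{b2}) are integrable at $t=0$ for $k\le5$ and $k\le3$ respectively. So the derivatives listed in i) extend continuously to $t=0$, $\lambda\ge\lambda_c$. Define
\[ U(\xi,\lambda):=U^\infty_{t(\lambda)}(\xi,\lambda),\qquad t(\lambda):=16(\lambda_c-\lambda)_+/\epsilon_0 . \]
For $k\le3$ the first bound in (\ref{b2}) vanishes at $t=0$. Hence the corner of $t(\lambda)$ does not affect the continuity of $\partial_\lambda U^{(k)}$. Now i) follows from (\ref{b1}) and (\ref{b2}). Part ii) follows from (\ref{crit}) and the first bound in (\ref{adm}).

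\emph{IV. Removing the cutoff.} We use the infrared bound \cite{FSS,FILS}. Consider a probability measure proportional to $e^{-\frac\beta2(\phi,A\phi)}\prod_x\mu(\dd\phi_x)$ on an even torus, where $\mu$ has Gaussian decay and need not be even. If the couplings $-A_{xy}$ are reflection positive across the planes between sites, then
\[ |\Lambda|^{-1}\Big\langle\Big|\sum_xe^{ikx}\phi_x\Big|^2\Big\rangle\le\frac1{\beta\hat A(k)}\qquad(k\ne0). \]
This applies to our measure at $t=0$ with constant $f$, with $\beta=N\lambda$. For $\alpha=2$ the couplings are nearest-neighbour. For $\alpha<1$ they equal $c\int_0^\infty(s-\Delta)^{-1}_{xy}s^{\alpha/2}\dd s$, a mixture of reflection positive kernels.

Suppose that $w$ is differentiable at $f$, and let $\xi:=w'(f)$. By the exponential Chebyshev inequality, the spatial average of $\phi$ tends to $\xi$ in $L^2$ as $L\to\infty$. The other Fourier modes are controlled by the infrared bound and Lemma \ref{cutoff} d). Thus, for fixed $t>0$, in the measure without cutoff,
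\[ |\Lambda|^{-1}\big\langle(\phi-\xi,R_t(\phi-\xi))\big\rangle\le Ct^{d/\alpha}+o(1). \]
By Jensen's inequality,
\begin{align*}
W_t(f+\lambda t\xi)-\tfrac{\lambda t}2\xi^2|\Lambda|&=W_0(f)+\frac1N\log\Big\langle e^{-\frac{N\lambda}2(\phi-\xi,R_t(\phi-\xi))}\Big\rangle\\
&\ge W_0(f)-|\Lambda|\big(Ct^{d/\alpha}+o(1)\big).
\end{align*}
Set $F(y):=U_t(y)-fy$ for $y\in\R$. A constant source produces a constant profile. So the left side equals $-|\Lambda|\min_y[F(y)+\frac{\lambda t}2(y-\xi)^2]$. Since $\Phi_0\le\Phi_t$ by (\ref{wet}), we also have $W_0(f)\ge-|\Lambda|\min F$. Let $L\to\infty$ along the subsequence. With $U_t^\infty$ in place of $U_t$, we get
\[ \min_y\Big[F(y)+\frac{\lambda t}2(y-\xi)^2\Big]\le\min F+Ct^{7.5}. \]
At a minimiser $y$ of the left side, $F(y)\le\min F+Ct^{7.5}$ and $(y-\xi)^2\le Ct^{6.5}$. Since $F''$ is bounded, $F'(y)^2\le C(F(y)-\min F)$. Taylor's formula now gives
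\[ F(\xi)\le\min F+Ct^{6.5}. \]
This extends to $\xi=\xi^\pm$ at every $f$, by approaching $f$ from one side through points of differentiability. To obtain iii), take $t=t(\lambda)$ if $\lambda<\lambda_c$, and let $t\to0$ if $\lambda\ge\lambda_c$.
\end{proof}

\section{Analysis of the variational principle near the critical point}\label{sec:analysis}

In this section we prove Theorem \ref{main}. The number $N$ is large and fixed.

\subsection{The equation of state}

By Theorem \ref{var} and (P3), $U''(\cdot,\lambda_c)$ vanishes at a single point $\xi_c$ and is positive elsewhere. Hence $U'''(\xi_c,\lambda_c)=0$. Set
\[ a_0:=\partial_\lambda U''(\xi_c,\lambda_c),\quad b_0:=\tfrac16U^{(4)}(\xi_c,\lambda_c),\quad f_0(\lambda):=U'(\xi_c,\lambda),\quad\tau:=\lambda_c-\lambda . \]
Then $a_0,b_0>0$ and $f_0$ is $C^1$. The quantities in Theorem \ref{main} are defined by
\begin{gather*}
J_c:=\frac1{2\lambda_c},\qquad h_0(J):=J+2Jf_0\Big(\frac1{2J}\Big),\qquad h_c:=h_0(J_c),\\
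m_c:=\lambda_c\xi_c-f_0(\lambda_c),\qquad a:=2a_0,\qquad b:=b_0/\lambda_c^4 .
\end{gather*}
Their limits as $N\to\infty$ follow from Theorem \ref{var} i), ii). Indeed $\lambda_c\to\lambda_*$, $\xi_c\to\xi_*$, $a_0\to1$, $6b_0\to-p^{(4)}(\xi_*)$, $f_0(\lambda_c)\to\lambda_*\xi_*-m_*$ and $f_0'(\lambda_c)\to\xi_*$.

\begin{proof}[Proof of Theorem \ref{main} iii)]
We have $U'''(\xi_c+v,\lambda)=6b_0v+O(v^2+|\tau|)$. Integrating twice,
\begin{equation}\label{exp}
U'(\xi_c+v,\lambda)=f_0(\lambda)-\sigma v+b_0v^3+O(|\tau|v^2+v^4),
\end{equation}
where $\sigma:=-U''(\xi_c,\lambda)=a_0\tau+o(\tau)$. Since $U''$ is bounded, Theorem \ref{var} iii) implies the \emph{consistency equation}
\begin{equation}\label{ce}
U'(\xi^\pm,\lambda)=f+O(\tau_+^3).
\end{equation}
The function $U'(\cdot,\lambda_c)$ is an increasing homeomorphism of $\R$. Hence $v:=\xi^\pm-\xi_c$ tends to $0$ as $(h,J)\to(h_c,J_c)$. Now
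\[ f-f_0(\lambda)=\lambda(h-h_0(J)),\qquad\tau\sim2\lambda_c^2(J-J_c), \]
and, by (\ref{exp}) and (\ref{ce}),
\begin{equation}\label{mv}
m^\pm-m_c=\lambda v-(f-f_0(\lambda))+O(\tau)=\lambda_cv+O(|\tau|+|v|^3).
\end{equation}
Substituting these relations in (\ref{exp}) and (\ref{ce}) gives (\ref{landau}).
\end{proof}

\subsection{The wall}

\begin{proof}[Proof of Theorem \ref{main} ii)]
Let $\tau>0$ be small. Set
\[ v_0:=(\sigma/b_0)^{1/2},\qquad\rho:=\frac{f-f_0(\lambda)}{b_0v_0^3},\qquad y^\pm:=\frac{\xi^\pm-\xi_c}{v_0}. \]
By (\ref{exp}), uniformly in $f$ and for bounded $y$,
\begin{equation}\label{quartic}
\Psi(y):=\frac{U(\xi_c+v_0y,\lambda)-U(\xi_c,\lambda)-fv_0y}{b_0v_0^4}=\frac{y^4}4-\frac{y^2}2-\rho y+O(\sqrt\tau).
\end{equation}
By Theorem \ref{var} iii), $\Psi(y^\pm)\le\min\Psi+O(\tau^4)$. For $|y|<1/2$ the polynomial in (\ref{quartic}) is at least $-1/8-|\rho|/2$. At one of the points $\pm1$ it equals $-1/4-|\rho|$. Hence $|y^\pm|\ge1/2$ for \emph{every} $f$.

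The numbers $\xi^\pm$ are the one-sided derivatives of a convex function of $f$, and they run from $-\infty$ to $+\infty$. So there is a unique $f=\bar f$ at which $y^-\le-1/2$ and $y^+\ge1/2$. This is the jump, and we set $\gamma(J):=J+2J\bar f$.

From now on let $f=\bar f$. By (\ref{ce}), $\int_{\xi^-}^{\xi^+}U''=O(\tau^3)$. On the other hand $U''(\xi_c+v,\lambda)\ge c\min(v^2,1)-C\tau$. Therefore $y^\pm$ are bounded. Comparing $\Psi(y^\pm)$ with $\Psi(-y^\pm)$ gives $\rho y^\pm\ge-C\sqrt\tau$ for both signs. Thus $\rho=O(\sqrt\tau)$, that is $\gamma(J)=h_0(J)+O(\tau^2)$.

Equations (\ref{exp}) and (\ref{ce}) now read $(y^\pm)^3-y^\pm=O(\sqrt\tau)$. Hence $y^\pm=\pm1+O(\sqrt\tau)$. By (\ref{mv}),
\[ m^\pm-m_c=\pm\lambda_cv_0+O(\tau). \]
Since $\lambda_c^2v_0^2\sim a(J-J_c)/b$, this proves both statements.
\end{proof}

\subsection{Compressibility and correlations}

\begin{proof}[Proof of Theorem \ref{main} i)]
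Let $\lambda\ge\lambda_c$. Then $U''(\xi,\lambda)\ge U''(\xi,\lambda_c)+|\tau|/2$, which is positive except at $(\xi_c,\lambda_c)$. Equation (\ref{ce}) is exact, so $\xi^+=\xi^-=:\xi$ is its unique solution. Differentiating it gives
\begin{equation}\label{chi}
\chi=\frac{\lambda^2}{U''(\xi,\lambda)}-\lambda .
\end{equation}
As $\lambda\downarrow\lambda_c$, the minimum point of $U''(\cdot,\lambda)$ tends to $\xi_c$. By the continuity of $\partial_\lambda U''$, we get $\min U''(\cdot,\lambda)\sim a_0|\tau|\sim a\lambda_c^2(J_c-J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iv)]
Keep $\lambda\ge\lambda_c$, $f$ and $\xi$ as above. Along the subsequence of tori used to define $U$, let $t=t(L)\to0$ so slowly that $(t,\lambda)$ is admissible, $t|\Lambda|\to\infty$, $U_t'(\xi)\to f$ and $U_t''(\xi)\to U''(\xi,\lambda)$. Consider the measure with cutoff $t$ and constant profile $\xi$. Its source $U_t'(\xi)+\lambda t\xi$ tends to $f$, and $\|C_t-C_0\|\le Ct$. By (\ref{HS}), the conditional distributions of the variables $m_x$ converge uniformly to those of the model. So every weak limit is a translation invariant Gibbs state. Its density is $\lambda\xi-f=m$.

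By (\ref{HS}) again, $N$ times the covariance matrix of $(m_x)$ is $C_t^{-1}GC_t^{-1}-C_t^{-1}$. Here
\[ \hat G^{-1}=U_t''(\xi)+\lambda\hat A+\lambda\hat R_t+\hat Z,\qquad Z:=\nabla^2\Phi_t(\xi)-\bar\Phi_t''(\xi). \]
By (\ref{b1}) and Lemma \ref{B1}, $|\hat Z|\le C\hat A/N$. Along a further subsequence $Z$ converges in $\ell^1$, because its moments are bounded. Lemma \ref{cutoff} b) and admissibility give $\hat G^{-1}\ge c(t+\hat A)$. Thus the zero mode is negligible, and the other modes are dominated by the integrable function $C|k|^{-\alpha}$. In the limit
\[ N\hat S=\frac{\lambda^2(1+\hat A)^2}{U''(\xi,\lambda)+\lambda\hat A+\hat Z}-\lambda(1+\hat A). \]
Near the critical point $U''(\xi,\lambda)$ is small, and it is comparable to $\chi^{-1}$ by (\ref{chi}). This gives the claim for small $k$.
\end{proof}

\section*{Appendix}
\subsection*{A. Properties of the function $p_N$}

We check (P1)--(P3) for monomers and dimers. Let $x=e^\xi$, $n=\lfloor N/2\rfloor$ and $M_0=N-2n$. The partition function of a cell is
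\[ e^{Np_N(\xi)}=\sum_{j=0}^n\frac{N!\,(2N)^{-j}}{j!\,(N-2j)!}\,x^{N-2j}=x^{M_0}\prod_{i=1}^n(x^2+r_i),\qquad r_i>0, \]
because its zeros are purely imaginary \cite{HL}. Each derivative of $\xi\mapsto\log(e^{2\xi}+r)$ is bounded uniformly in $r>0$. This proves (P1).

Let $M$ be the number of monomers. The product formula shows that $(M-M_0)/2$ is distributed as a sum of $n$ independent Bernoulli variables. Hence
\[ p_N''\le\frac2N\min\big(\langle M-M_0\rangle,\ \langle N-M\rangle\big). \]
Comparing consecutive terms of the sum gives $\langle M(M-1)\rangle=Nx^2\langle N-M\rangle$. Thus $\langle N-M\rangle\le Nx^{-2}$. Since $(M-M_0)^2\le2M(M-1)$, we also have $\langle M-M_0\rangle\le\sqrt2Nx$. This proves (P2).

By \cite[Proposition 2 and Remark 4]{ACM}, $p_N\to p$, where $p'=g=\frac12(\sqrt{x^4+4x^2}-x^2)$. One has $g'=\psi(g)$ with $\psi(y)=2y(1-y)/(2-y)$. The function $\psi$ has $\psi''<0$ on $(0,1)$ and is maximal at $m_*=2-\sqrt2$. At the corresponding point $g'''=\psi''\psi^2<0$. This proves (P3), with $\lambda_*=6-4\sqrt2$.

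\subsection*{B. Technical results about lattice operators}
\renewcommand{\thelem}{B\arabic{lem}}
\setcounter{lem}{0}

Let $\nabla_i$ be the forward difference in direction $i$. We use the standard bounds
\[ e^{r\Delta}(x,y)\le C(r^{-d/2}+L^{-d}),\qquad\|\nabla_ie^{r\Delta}\|\le C(1+r)^{-1/2}. \]
We also use the near-diagonal lower bound and the parabolic Harnack inequality \cite{De}. For $r\ge1$, $|x-y|\le\sqrt r$ and every $\nu\ge0$, they state that
\begin{equation}\label{harnack}
e^{r\Delta}(x,y)\ge cr^{-d/2},\qquad(e^{r\Delta}\nu)_x\le C(e^{2r\Delta}\nu)_y .
\end{equation}
They pass from $\Z^d$ to the torus by periodisation.

\begin{proof}[Proof of Lemma \ref{cutoff}]
Set $P_s:=e^{r(s)\Delta}$ with $r(s):=(c_0/s)^{2/\alpha}$, where $c_0>0$ is chosen below. For $1\le j\le4$,
\begin{equation}\label{Pmom}
\sum_zP_s(0,z)\,\ds(z)^j\le\begin{cases}Cs^{-j/2}&\text{if }s\le1,\\ Cs^{-2/\alpha}&\text{if }s\ge1.\end{cases}
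\end{equation}
Let $\theta:=1/200$. By (\ref{Pmom}), $\|P_s\|_t\le1+C\eta$ whenever $s\ge\theta t$.

If $\alpha=2$, set
\[ R_t:=\frac1{1-\theta}\int_{\theta t}^tP_s\,\dd s,\qquad A_t:=A,\qquad Y_t:=\frac1{\kappa(1-\theta)}\int_{\theta t}^t\dd s\int_0^{r(s)}e^{r\Delta}\dd r . \]
Then $t-R_t=AY_t$ and $\|Y_t\|=c_0\log(1/\theta)/(\kappa(1-\theta))$. So b) holds if $c_0$ is small. The matrix $\dot R_t=(P_t-\theta P_{\theta t})/(1-\theta)$ is positive semidefinite, because $P_t\ge P_{\theta t}\ge0$. Part c) follows from (\ref{Pmom}), since $(1+\theta)/(1-\theta)<1.011$ and $\|Y_t\|_{(4)}\le C$ for $t\ge1$.

If $\alpha<1$, choose $c_0:=\kappa/\Gamma(1-\alpha/2)$, so that $A=\int_0^\infty(1-P_s)\dd s$. Set
\[ R_t:=\int_0^tP_s\,\dd s,\qquad A_t:=\int_t^\infty(1-P_s)\,\dd s,\qquad Y_t:=0 . \]
Parts a) and b) are immediate. By (\ref{Pmom}), $\sum_z|A_t(0,z)|\ds(z)^j\le C\min(t,1)^{1-j}$ for $1\le j\le4$. This gives c).

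In both cases the first bound in d) follows from the upper bound on the heat kernel. The second follows from $\hat R_t(k)\le te^{-c|k|^2r(t)}$ and $\hat A(k)\ge c|k|^\alpha$, by comparing the sum with an integral.
\end{proof}

\begin{lem}\label{B1}
If $Z$ is invariant and has zero row sums, then $Z=AY$ for a convolution $Y$ with $\|Y\|\le C\|Z\|_{(3)}$. For $Z=1-e^{r\Delta}$, $r\ge1$, one can take $\|Y\|\le Cr^{\alpha/2}$.
\end{lem}

\begin{proof}
Let $\alpha<1$, and take $Y=(\kappa\Gamma(\alpha/2))^{-1}\int_0^\infty Ze^{s\Delta}s^{\alpha/2-1}\dd s$. Since $Z$ has zero row sums,
\[ \|Ze^{s\Delta}\|\le C\sum_z|Z_{0z}|\min(1,|z|s^{-1/2}). \]
Hence $\|Y\|\le C\sum_z|Z_{0z}||z|^\alpha$, which gives both statements.

Let $\alpha=2$. The second statement follows from $1-e^{r\Delta}=-\Delta\int_0^re^{s\Delta}\dd s$. For the first, lift the kernel of $Z$ symmetrically to $[-L/2,L/2]^d$, and set $c_Z:=\frac12\sum_zZ_{0z}z_1^2$. By symmetry, the moments of order $0$, $1$ and $2$ of $Z-c_Z\Delta$ vanish. The discrete Taylor formula then gives
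\[ Z=c_Z\Delta+\sum_{i,j,k}\nabla_i\nabla_j\nabla_kB_{ijk}, \]
for convolutions with $\|B_{ijk}\|\le C\|Z\|_{(3)}$. Finally $\nabla_i\nabla_j\nabla_k=-\Delta\int_0^\infty\nabla_i\nabla_j\nabla_ke^{s\Delta}\dd s$, and the integrand has norm at most $C(1+s)^{-3/2}$.
\end{proof}

\begin{lem}\label{B2}
Let $G_0$ have non-negative entries, and suppose that $\|G_0Au\|\le C\|u\|$ for all vectors $u$. Define $[\,\cdot\,]$ and $\tn\cdot$ as in the proof of Proposition \ref{cov}. Then (\ref{kato}) holds.
\end{lem}

\begin{proof}
We may assume that $E$ and $F$ have non-negative entries. Suppose first that $\|E\|\le1$, and that $E_{xy}=0$ for $\ds(x-y)>\ell$, where $\ell\ge1$. Set $r:=\ell^{4/\alpha}$, and let $\nu$ be a row of $G_0$. By hypothesis $\sum_x|(A\nu)_x|\le C$. By Lemma \ref{B1}, both $e^{r\Delta}\nu$ and $e^{2r\Delta}\nu$ are within $C\ell^2$ of $\nu$ in $\ell^1$. Using the row sums of $E$, and then (\ref{harnack}) and the column sums of $E$, we get
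\begin{align*}
(\nu,EF)&\le C\ell^2\|F\|+(e^{r\Delta}\nu,EF)\\
&\le C\ell^2\|F\|+C(e^{2r\Delta}\nu,F)\le C\ell^2\|F\|+C(\nu,F).
\end{align*}
Thus $[EF]\le C\ell^2[F]$. Taking for $E$ a translation gives the second bound in (\ref{kato}). Splitting a general $E$ according to the dyadic scale of $\ds(x-y)$ gives the first.

The third bound follows from the second, once we show that $(u^z-u)^2$ is at most $C\ds(z)^2$ times an average of translates $\E(u)^{y}$ with $|y|\le|z|$. For $\alpha=2$, apply the Cauchy-Schwarz inequality along a shortest path. For $\alpha<1$, (\ref{harnack}) gives
\[ |A_{xy}|=\int_0^\infty P_s(x,y)\,\dd s\ge c|x-y|^{-d-\alpha}\qquad(x\ne y). \]
Average the inequality $(u_{x+z}-u_x)^2\le2(u_y-u_x)^2+2(u_y-u_{x+z})^2$ over the ball $|y-x|\le|z|$. The result is
\[ (u_{x+z}-u_x)^2\le C|z|^\alpha\big(\E(u)_x+\E(u)_{x+z}\big).\qedhere \]
\end{proof}

\end{document}
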